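\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\bigast}{\text{\Large$\ast$}}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
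\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\hX}{\widehat X}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\lt}[1]{\langle #1\rangle}

\title{Free products and the cohomology of symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Miller, Pal and Patzt showed that the Steinberg homology of symplectic groups is a comodule over that of general linear groups. We find the structure of this comodule, with complex coefficients, for every number ring $R$. The dual algebra is a free product, the dual module is the sum of a free module and an induced module, and both have finitely many generators in each homological degree. We deduce a formula for the top-degree rational cohomology of $\Sp_{2n}(R)$, a linear recurrence for the Betti numbers in each codimension, and vanishing theorems. In particular, $H^{n^2-i}(\Sp_{2n}(\Z);\Q)=0$ for $i<\frac23n-2$.
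\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove a structure theorem for the comodule that Miller--Pal--Patzt \cite{MPP} attach to the symplectic groups of a number ring. The theorem replaces their lower bounds on high-dimensional cohomology by exact growth rates, and it also yields vanishing results. We first fix notation.

\subsection{Borel--Serre duality}
Let $F$ be a number field with $r_1$ real places, $r_2$ complex places, ring of integers $R$ and class number $c$. Put $r=r_1+r_2$, so that $r=1$ exactly when $F$ is $\Q$ or imaginary quadratic. By Borel--Serre \cite{BS}, $\Sp_{2n}(R)$ has virtual cohomological dimension $\nu_{2n}=r_1n(n+1)+r_2n(2n+1)-n$. We study the codimension-$i$ Betti numbers
\[\beta_{n,i}=\dim_\Q H^{\nu_{2n}-i}(\Sp_{2n}(R);\Q).\]
Let $\St$ and $\St^\omega$ denote the linear and symplectic Steinberg modules over $\C$. Set
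\[\mathbf B_{n,i}=\bigoplus_{[\Lambda]}H_i(\GL(\Lambda);\St(\Lambda\otimes_RF)),\qquad \mathbf A_{n,i}=H_i(\Sp_{2n}(R);\St^\omega(F^{2n})),\]
where $\Lambda$ runs over the isomorphism classes of projective $R$-modules of rank $n$. We call $n$ the \emph{rank} and $i$ the \emph{degree}. Borel--Serre duality gives $\dim\mathbf A_{n,i}=\beta_{n,i}$.

\subsection{Free products and symplectic groups}
The Hopf algebra structure on $\mathbf B$ is due to Ash--Miller--Patzt \cite{AMP} and Brown--Chan--Galatius--Payne \cite{BCGP}. The main theorem of \cite{MPP} makes $\mathbf A$ a comodule algebra over $\mathbf B$. That paper also shows that $\mathbf A$ surjects onto the tensor product of a subalgebra of $\mathbf B$ with a space of indecomposables. For $R=\Z$, Pal--Payne \cite{PP} prove that the dual of $\mathbf A$ is free over the weight-zero Hopf algebra of \cite{BCGP}.

Let $U$ and $M$ be the bigraded duals of $\mathbf B$ and $\mathbf A$. Then $U$ is an associative algebra and $M$ is a left $U$-module. Write $T(E)$ for the tensor algebra on $E$ and $\ast$ for the free product of algebras.

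\begin{theorem}\label{main}
Let $R$ be any number ring. There are bigraded subalgebras $U_\chi\subseteq U$ indexed by the characters of the narrow class group, a $U_1$-submodule $M_1\subseteq M$, and bigraded subspaces $E\subseteq U$ and $E^\omega\subseteq M$, such that multiplication gives isomorphisms
\[U\cong T(E)\ast\bigast_\chi U_\chi,\qquad M\cong (U\otimes_{U_1}M_1)\oplus(U\otimes E^\omega).\]
For each $i$, the degree-$i$ parts of $U_\chi$, $M_1$, $E$ and $E^\omega$, summed over all ranks, are finite-dimensional.
\end{theorem}

The pieces $U_\chi$ and $M_1$ come from invariant differential forms. The spaces $E$ and $E^\omega$ contain the cuspidal cohomology. Proposition~\ref{charbounds} and Theorem~\ref{excbounds} bound the ranks of all of these linearly in $i$.

\subsection{Growth and vanishing}
If $F$ is imaginary quadratic, put
\[b=\sum_{[\Lambda],\ \rk\Lambda=2}\dim H^1_{\rm cusp}(\GL(\Lambda);\C),\qquad b^\omega=\dim H^1_{\rm cusp}(\SL_2(R);\C).\]
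For all other fields put $b=b^\omega=0$. Let $D(t)=1-(c-1)t-bt^2(1+t)$.

\begin{corollary}\label{cortop}
For every number ring,
\[\sum_{n\ge0}\beta_{n,0}\,t^n=\frac{1+b^\omega t(1+t)}{D(t)}.\]
In particular, $\dim H^{\nu_{2n}}(\Sp_{2n}(R);\Q)=(c-1)^n$ if $F$ is not imaginary quadratic.
\end{corollary}

The inequality $\beta_{n,0}\ge(c-1)^n$ is due to Br\"uck--Himes \cite{BH}. It is extended in \cite[Corollary 1.2]{MPP} to $\beta_{n,i}\geq(c-1)^{n-m}$ for the codimensions $i=\nu_{2m}$. The next result covers every codimension and includes upper bounds.

\begin{corollary}\label{corgrowth}
Let $R$ be a number ring and let $i\ge0$.
\begin{enumerate}
\item $\beta_{n+1,i}\ge(c-1)\beta_{n,i}$ for all $n$.
\item $D(t)^{i+1}\sum_n\beta_{n,i}t^n$ is a polynomial.
\item If $r\ge2$ and $c\ge2$, then $\beta_{n,i}=p_i(n)(c-1)^n$ for large $n$, where $p_i$ is a polynomial of degree exactly $i$.
\end{enumerate}
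\end{corollary}

\begin{corollary}\label{corvanish}
Suppose $c=1$. Then $H^{\nu_{2n}-i}(\Sp_{2n}(R);\Q)=0$ in the following cases:
\begin{enumerate}
\item $r\ge2$ and $i<\min\left(1,\frac{r-1}3\right)n$;
\item $R=\Z$ and $i<\frac23n-2$;
\item $F$ is imaginary quadratic, $b=0$ and $i<\frac15(n-2)$.
\end{enumerate}
\end{corollary}

To our knowledge, such vanishing was known only for $i=0$ and $R$ Euclidean (see \cite{BSRS}), and for $i=1$ and $R=\Z$ \cite{BPS}. For $\SL_n(\Z)$, the Church--Farb--Putman vanishing conjecture was recently proved by Deng \cite{Den}.

\begin{example}\label{ex29}
For $F=\Q(\sqrt{29})$ we will see that $\beta_{3m,m}\neq0$ for all $m$. So the range $i<n/3$ for $r=2$ cannot be improved. This is a symplectic counterpart of \cite[Theorem 1.5]{BMP}.
\end{example}

\begin{remark}
For $R=\Z$, the range predicted in \cite{BPS} is $i<n$. We do not prove this: our estimates ignore the differentials in Franke's spectral sequence, and some terms of that spectral sequence lie in the predicted range. We do obtain the range $i<n$ when $c=1$ and $r\ge4$. Unlike \cite{MPP}, we say nothing about other Dedekind domains, coefficients of positive characteristic, or congruence subgroups.
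\end{remark}

\subsection{Overview}
In Section~\ref{review}, we encode systems of Hecke eigenvalues as words. In Section~\ref{gap}, we combine theorems of Zucker and Howe--Moore to see which words occur in the cohomology of the reductive Borel--Serre compactification. The decompositions of Theorem~\ref{main} follow in Section~\ref{free}. Section~\ref{degrees} bounds the generators, and Section~\ref{conseq} proves the corollaries.

Several ideas have precedents. Jansen \cite{Jan} relates Steinberg homology to the bar construction on reductive Borel--Serre spaces. Franke \cite{Fr08} computes the summand of cohomology corresponding to $U_1$ and $M_1$. Section~\ref{degrees} follows Li--Sun \cite{LS} and Deng \cite{Den} in estimating the terms of Franke's filtration, and follows \cite{Den} in using the weight bounds of Chenevier--Lannes. Deng also separates cuspidal supports for $\GL_n$ over $\Q$ using Eisenstein series, which is related to Proposition~\ref{unlinked}.

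\section{Review of compactifications and Hecke operators}\label{review}

In this section, we identify $U$ and $M$ with compactly supported cohomology and set up notation for Hecke eigenvalues.

\begin{convention}
Cohomology has complex coefficients. The letter $G$ denotes $\GL_n$ or $\Sp_{2n}$ over $F$, with derived group $G'$ and semisimple rank $\rk G$, equal to $n-1$ or $n$ respectively. The half sum of the positive roots is $\rho=(\frac{n-1}2,\dots,\frac{1-n}2)$ or $(n,\dots,1)$. Put $S=\{1,\dots,\rk G\}$. For $I\subseteq S$, let $P_I$ be the stabilizer of the standard (isotropic) flag with dimensions in $I$. Its Levi quotient $L_I$ is a product of general linear groups and at most one symplectic group, which we call \emph{blocks}. The letter $\chi$ denotes a character of the narrow class group, viewed as a Hecke character. When $G$ is symplectic, $\chi\circ\det$ is the trivial character.
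\end{convention}

\subsection{The reductive Borel--Serre compactification}
Let $K_f=G(\widehat R)$ and let $K_\infty$ be a maximal compact subgroup of $G(F_\infty)$. Let $A_G$ be the group of positive real scalars for $\GL_n$, and the trivial group for $\Sp_{2n}$. Put
\[[G]=G(F)A_G\backslash G(\A),\qquad X_G=[G]/K_\infty K_f.\]
The components of $X_G$ are the quotients of $D_G=G(F_\infty)/A_GK_\infty$ by the groups $\GL(\Lambda)$, or by $\Sp_{2n}(R)$.

The reductive Borel--Serre compactification $\hX_G$ arises from the Borel--Serre compactification by collapsing the nilmanifolds in the boundary faces; see \cite{GHM,Zuc}. It has one stratum $X_{L_I}$ for each $I\subseteq S$, the product of the spaces of the blocks. The closure of this stratum is the corresponding product $\hX_{L_I}$, and $\hX_{L_I}\cap\hX_{L_J}=\hX_{L_{I\cup J}}$. For $J\subseteq S$, let $Y_J$ be the complement in $\hX_G$ of $\bigcup_{k\in J}\hX_{L_{\{k\}}}$. There is a Mayer--Vietoris spectral sequence
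\begin{equation}\label{MV}
\mathrm E_1^{p,q}=\bigoplus_{I\subseteq J,\ |I|=p}H^q(\hX_{L_I})\ \Longrightarrow\ H_c^{p+q}(Y_J).
\end{equation}
Note that $Y_S=X_G$ and $Y_{S\setminus\{k\}}=X_G\cup X_{L_{\{k\}}}$.

\begin{lemma}\label{product}
For $n\geq 1$ we have $U_{n,i}=H_c^{n-1+i}(X_{\GL_n})$ and $M_{n,i}=H_c^{n+i}(X_{\Sp_{2n}})$. Up to a sign depending on the bidegrees, the products $U\otimes U\to U$ and $U\otimes M\to M$ are the connecting maps $H_c^q(X_{L_{\{k\}}})\to H_c^{q+1}(X_G)$.
\end{lemma}

\begin{proof}
The Borel--Serre bordification $\overline D$ of $D_G$ is contractible. Its boundary is covered by the contractible closed faces $\overline e(P)$ of the maximal parabolics, and the nerve of this cover is the Tits building \cite{BS}. So $H_*(\overline D,\partial\overline D)$ is the Steinberg module in degree $\rk G$. Equivariant homology gives the first claim.

The boundary map to $H_{\rk G-1}(\overline e(P),\partial\overline e(P))$ restricts a top cycle of the building to the chambers containing the vertex $P$. It kills an apartment class if $P$ is not in the apartment. Otherwise it gives the class of the corresponding apartment in the link of $P$. Up to orientation conventions, this is the coproduct of \cite[\S4.1]{MPP}. Collapsing the nilmanifolds induces the projection from the parabolic to the Levi, which is the remaining step in the definition of the coproduct on homology \cite[\S4.3]{MPP}.
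\end{proof}

\subsection{Eigensystems as words}
An \emph{eigensystem} $\phi$ for $G$ is a character of the Hecke algebra of $(G(\A_f),K_f)$. We write $V_\phi$ for the generalized eigenspace in a Hecke module $V$. At a finite place $v$, the system $\phi$ belongs to the spherical constituent of an \emph{unnormalized} principal series $\Ind(\eta_v)$. Here $\eta_v=(\eta_{v,1},\dots,\eta_{v,n})$ is a tuple of unramified characters, and $\eta_v|\cdot|^{-\rho}$ is well defined up to the Weyl group.

The \emph{concatenation} $\phi'\phi''$ of an eigensystem for $\GL_k$ with one for $\GL_{n-k}$ or $\Sp_{2(n-k)}$ is defined by concatenating these tuples. The Hecke algebra acts on \eqref{MV} and on the connecting maps. Taken over all levels, the cohomology of the strata of type $I$ is the unnormalized induction from $P_I(\A_f)$ of that of $L_I$. Hence eigensystems of the blocks of $L_I$ contribute their concatenation.

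\begin{definition}
Write $|\eta_{v,j}|=|\cdot|_v^{e_j}$, and choose $\eta_v$ so that $\rho-e$ is dominant. Call $\phi$ \emph{bounded} if, for all $v$, we have $e_1+\dots+e_k\ge0$ for all $k$, with equality for $k=n$ when $G=\GL_n$. An index $k\in S$ is a \emph{cut} if $e_1+\dots+e_k=0$ for all $v$. A \emph{letter} is a bounded eigensystem without cuts. A letter is \emph{exceptional} if $\rk G\ge1$.
\end{definition}

Each $\chi$ gives a letter $\lt\chi$ for $\GL_1$, and the group $\Sp_0$ has one letter $\varnothing$. The eigensystem of $\chi\circ\det$ on $\GL_n$ is $\lt\chi^n$. That of the trivial representation of $\Sp_{2n}$ is $\lt1^n\varnothing$.

\begin{lemma}\label{words}
A concatenation of bounded eigensystems is bounded, and its cuts are the junctions together with the cuts of the factors. Every bounded eigensystem is uniquely a concatenation of letters.
\end{lemma}

\begin{proof}
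Dominance of $\rho-e$ means that $e_j-e_{j+1}\le1$, and also $e_n\le1$ if $G$ is symplectic. If $\phi'$ and $\phi''$ are bounded, then the last exponent of $\phi'$ is at most $0$ and the first exponent of $\phi''$ is at least $0$. So the concatenated tuple satisfies the dominance condition, which gives the first claim. Conversely, at a cut $k$ the same inequalities show that the dominance condition is strict at $k$. The stabilizer of $\rho-e$ therefore lies in the Weyl group of $L_{\{k\}}$, and $\phi$ splits uniquely at $k$.
\end{proof}

\begin{lemma}\label{decay}
Suppose that for every finite $v$, the spherical representation $\pi_v$ attached to $\phi$ has unitary central character, and its spherical function tends to zero at infinity on each coset of $G'(F_v)$. Then $\phi$ is a letter.
\end{lemma}

\begin{proof}
The condition on the centre gives $e_1+\dots+e_n=0$ for $\GL_n$. Since $\pi_v$ is irreducible, all its matrix coefficients tend to zero on $G'(F_v)$. As $e-\rho$ is antidominant, $\pi_v$ embeds in $\Ind(\eta_v)$; this is the standard consequence of the Gindikin--Karpelevich formula \cite{Cas80}. So $\eta_v$ is a quotient of the unnormalized Jacquet module. By \cite[Theorem 4.3.3]{Cas}, some matrix coefficient equals $\eta_v(a)$ for all sufficiently contracting $a$ in the torus. Let $a$ go to infinity along a multiple of the $k$th fundamental coweight. The decay of $\eta_v(a)$ gives $e_1+\dots+e_k>0$.
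\end{proof}

\section{Hecke operators on the compactification}\label{gap}

In this section, we show that only letters and characters occur in $H^*(\hX_G)$. The input is the following result \cite[Theorem 1 and \S3.1]{Zuc}.

\begin{theorem}[Zucker]\label{zucker}
For large finite $p$, the smooth forms $\omega$ on $X_G$ such that $\omega$ and $d\omega$ are $L^p$ locally on $\hX_G$ form a fine resolution of the constant sheaf on $\hX_G$.
\end{theorem}

Zucker works with semisimple groups at neat level. We pass to neat level and take invariants. The flat central factor for $\GL_n$ only enlarges the Euclidean cell in his local computation. Pullback and trace for change of level are maps of these resolutions, so the resulting isomorphism with $L^p$-cohomology is Hecke equivariant.

Let $\Omega_G(\chi)$ be the space of forms on $D_G$ that transform under $G(F_\infty)$ by $\chi_\infty\circ\det$. These forms are closed, and they give bounded forms on $X_G$ with the eigensystem of $\chi\circ\det$.

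\begin{proposition}\label{spectrum}
Every eigensystem in $H^*(\hX_G)$ is either an exceptional letter or the eigensystem of some $\chi\circ\det$. The generalized eigenspace of the latter is $\Omega_G(\chi)$.
\end{proposition}

\begin{proof}
View forms as $K_\infty$-equivariant vector-valued functions on $[G]/K_f$, and take $p\ge2$ large. Allowing measurable forms does not change $L^p$-cohomology \cite[\S12]{GT} and gives a complex of Banach spaces. Its cohomology is finite-dimensional, so the exact forms are a closed subspace. By Hahn--Banach, if closed forms tend weakly to zero in $L^p$, then their classes tend to zero.

By the unit theorem, the identity component of the centre of $G(F_\infty)$ acts on $\hX_G$ through a compact connected group. We may therefore restrict to forms invariant under it. Let $\Pi$ be the orthogonal projection onto the span of the finitely many functions $\chi\circ\det$. It is bounded on $L^p$ and commutes with $d$ and the Hecke operators. Its image is the sum of the spaces $\Omega_G(\chi)$, with zero differential. If $\rk G=0$, then $\ker\Pi=0$.

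Let $\omega\in\ker\Pi$ and fix a finite place $v$. By strong approximation, a vector of $L^2([G])$ fixed by $G'(F_v)$ is fixed by $G'(\A)$. The projections of the coefficients of $\omega$ to such vectors are therefore functions on the narrow class group, so they vanish. By the Howe--Moore theorem \cite{HM}, the translates $g\omega$ tend weakly to zero in $L^2$ as $g\to\infty$ in a coset of $G'(F_v)$. Their $L^p$-norms are constant, so they also tend weakly to zero in $L^p$.

It follows that the normalized Hecke operator of $g$ tends to zero on the cohomology of $\ker\Pi$. Its eigenvalues are the values at $g$ of the spherical functions. Central elements act by isometries, so Lemma~\ref{decay} applies.
\end{proof}

\begin{lemma}\label{restrict}
Let $L=L_{\{k\}}$. The map $H^*(\hX_G)\to H^*(\hX_L)$ sends the class of $\omega\in\Omega_G(1)$ to the class of its restriction $\omega_L$ to the symmetric space $D_L$ of $L$.
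\end{lemma}

\begin{proof}
Work at neat level near one boundary component, with parabolic $P$. Use horospherical coordinates $D_G=N\times\R\times D_L$, and let $t$ be the coordinate on $\R$. By reduction theory, the projection $\pr\colon D_G\to D_L$ descends to a retraction of a neighbourhood of this component onto it. In Siegel coordinates at a point of $\hX_L$, the fibres of $\pr$ have bounded volume. So $\pr^*$ maps Zucker's resolution on $\hX_L$ to the restriction to $\hX_L$ of his resolution on $\hX_G$. Hence the germ of $\pr^*\omega_L$ along $\hX_L$ represents $[\omega_L]$.

It remains to find a locally $L^p$ primitive of $\omega-\pr^*\omega_L$. The Lie derivative along $\partial_t$ is diagonalizable on the finite-dimensional complex of $P(F_\infty)$-invariant forms. Its kernel consists of the forms not involving the $N$-directions. By Cartan's formula, $\omega$ differs from its component in this kernel by the differential of a $P(F_\infty)$-invariant, hence bounded, form. That component is $\pr^*\omega_L+dt\wedge\pr^*\omega'$ with $\omega'$ invariant. The last term equals $d(t\pr^*\omega')$, and $t$ is $L^p$ on Siegel sets because the volume decays exponentially.
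\end{proof}

\section{Freeness of the comodule}\label{free}

In this section, we prove the two isomorphisms in Theorem~\ref{main} and bound the ranks of $U_\chi$ and $M_1$.

\subsection{The decomposition}
By \eqref{MV} and Proposition~\ref{spectrum}, every eigensystem in $U$ or $M$ is a word in exceptional letters and the letters $\lt\chi$ and $\varnothing$. Call the junction in $\phi'\phi''$ \emph{linked} if the letters on its two sides are $\lt\chi,\lt\chi$ for some $\chi$, or are $\lt1,\varnothing$.

\begin{proposition}\label{unlinked}
If the junction in $\phi'\phi''$ is not linked, then multiplication $U_{\phi'}\otimes U_{\phi''}\to U_{\phi'\phi''}$, respectively $U_{\phi'}\otimes M_{\phi''}\to M_{\phi'\phi''}$, is an isomorphism.
\end{proposition}

\begin{proof}
Let $k$ be the rank of $\phi'$ and put $\phi=\phi'\phi''$. By Lemma~\ref{words}, the source of the map is $H_c^*(X_{L_{\{k\}}})_\phi$. By Lemma~\ref{product} and the long exact sequence, it suffices to show that $H_c^*(Y_{S\setminus\{k\}})_\phi=0$. By \eqref{MV}, it suffices to show that $H^*(\hX_{L_I})_\phi=0$ when $k\notin I$.

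Suppose this group is nonzero. Then $\phi$ is a concatenation of eigensystems occurring for the blocks of $L_I$. Since $k\notin I$, the cut $k$ is a cut of one of them. By Proposition~\ref{spectrum}, that one is $\lt\chi^m$ or $\lt1^m\varnothing$. So the junction at $k$ is linked, a contradiction.
\end{proof}

\begin{definition}
Let $U_\chi=\bigoplus_{n\ge0}U_{\lt\chi^n}$ and $M_1=\bigoplus_{n\ge0}M_{\lt1^n\varnothing}$. Let $E\subseteq U$ and $E^\omega\subseteq M$ be the sums of the generalized eigenspaces of the exceptional letters.
\end{definition}

\begin{proof}[Proof of the isomorphisms in Theorem~\ref{main}]
Break a word $\phi$ at all its unlinked junctions. The pieces are exceptional letters, maximal runs $\lt\chi^m$, and possibly a final piece $\lt1^m\varnothing$ with $m\ge0$. By Proposition~\ref{unlinked}, $U_\phi$ or $M_\phi$ is the tensor product of the generalized eigenspaces of the pieces. For $U$, these tensor products are exactly the summands of the free product.

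In particular, $U=U'\otimes U_1$ as a right $U_1$-module, where $U'$ is the sum of the $U_\phi$ with $\phi$ not ending in $\lt1$. The words ending in $\varnothing$ contribute $U'\otimes M_1=U\otimes_{U_1}M_1$ to $M$. The remaining words contribute $U\otimes E^\omega$.
\end{proof}

\subsection{The contribution of characters}
We recall the invariant forms, which are computed by the compact duals \cite{Bor}. For $\GL_n$, the algebra $\Omega_G(1)$ is exterior. It has $r-1$ generators of degree $1$. It also has a generator of degree $2w-1$ for each complex place and each $2\le w\le n$, and for each real place and each odd $3\le w\le n$. Twisting by the sign character at a real place gives zero for $n$ odd, and multiples of the Euler class, of degree $n$, for $n$ even. For $\Sp_{2n}$, a real place contributes the cohomology of the Lagrangian Grassmannian, and a complex place that of the compact symplectic group.

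It follows that restriction of invariant forms from rank $n$ to rank $n-1$ is surjective. Its kernel lies in degrees at least $2n-1$ for $\GL_n$, and at least $2n$ for $\Sp_{2n}$.

\begin{proposition}\label{charbounds}
Let $n\ge1$.
\begin{enumerate}
\item If $\chi$ factors through the class group, then $U_\chi\cong U_1$ as bigraded vector spaces, and $(U_\chi)_{n,i}=0$ for $i<n-1$.
\item For all other $\chi$, we have $(U_\chi)_{n,i}=0$ for $i\le n$.
\item $(M_1)_{n,i}=0$ for $i<n$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (2), note that $\chi_\infty(-1)=1$ because $-1$ is a unit. So $\chi$ is nontrivial at two or more real places, and $\Omega_{\GL_m}(\chi)$ lies in degrees at least $2m$. The $\lt\chi^n$-part of \eqref{MV} therefore lies in degrees $n-1+i\ge2n$.

The isomorphism in (1) is multiplication by the locally constant function $\chi\circ\det$. So let $\chi=1$. Put $\cR=\bigoplus_n\Omega_{\GL_n}(1)^\vee$ and $\cS=\bigoplus_n\Omega_{\Sp_{2n}}(1)^\vee$, with $\C$ in rank zero. Block sum makes $\cR$ a graded-commutative algebra and $\cS$ an $\cR$-module. By Proposition~\ref{spectrum} and Lemma~\ref{restrict}, the relevant part of the first page of \eqref{MV} for $J=S$ is dual to a reduced bar complex. Thus $(U_1)_{n,i}$ and $(M_1)_{n,i}$ are subquotients of the duals of $\Tor^\cR(\C,\C)$ and $\Tor^\cR(\C,\cS)$ in rank $n$ and total degree $n+i$.

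Let $\sigma$ generate $\cR$ in rank $1$ and degree $0$. By the facts just recalled, $\sigma$ acts injectively on $\cR$ and $\cS$. In rank $n\ge1$, the quotient $\overline\cR=\cR/\sigma\cR$ lies in degrees at least $2n-1$, and $\overline\cS=\cS/\sigma\cS$ lies in degrees at least $2n$. Change of rings gives
\[\Tor^\cR(\C,\cS)=\Tor^{\overline\cR}(\C,\overline\cS),\qquad \Tor^\cR(\C,\C[\sigma])=\Tor^{\overline\cR}(\C,\C),\]
where $\C[\sigma]$ is the quotient of $\cR$ by its elements of positive degree. The bar complexes for the right-hand sides lie in total degrees at least $2n$ in rank $n$. This proves (3). The exact sequence $0\to\C[\sigma]\xrightarrow{\sigma}\C[\sigma]\to\C\to0$ shows that $\Tor^\cR(\C,\C)$ lies in total degrees at least $2n-1$, which proves (1).
\end{proof}

\section{Degrees of the exceptional generators}\label{degrees}

In this section, we prove the following bounds. Together with Proposition~\ref{charbounds}, they complete the proof of Theorem~\ref{main}.

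\begin{theorem}\label{excbounds}
The spaces $E_{n,i}$ and $E^\omega_{n,i}$ vanish unless the following inequalities hold.
\[\begin{array}{l|l|l}
& E_{n,i}\quad(n\geq2)&E^\omega_{n,i}\quad(n\geq1)\\ \hline
r\ge2& i\ge(r-1)(n-1)& i\ge(r-1)n\\
F\text{ imaginary quadratic}& n\le2i+2& n\le2i+1\\
F=\Q& i\ge\frac23(n+1)& i\ge\frac23(n-2)
\end{array}\]
In degree $0$, the space $E$ has dimension $b$ and lies in rank $2$, and $E^\omega$ has dimension $b^\omega$ and lies in rank $1$.
\end{theorem}

\subsection{Franke's filtration}
For a block $L_j$, let $K_j$ be a maximal compact subgroup of $L_j(F_\infty)$. Let $\mathfrak m_j$ be the Lie algebra of the subgroup of $L_j(F_\infty)$ on which the determinant has norm $\pm1$.

\begin{theorem}[Franke]\label{franke}
Suppose $\phi$ occurs in $H_c^q(X_G)$. Then there are a subset $I\subseteq S$, a unitary discrete automorphic representation $\pi=\boxtimes_j\pi_j$ of $L_I$ unramified at all finite places, and Weyl group elements $w_\tau$ indexed by the embeddings $\tau\colon F\to\C$, with the following properties. Put $\mu_\tau=w_\tau\rho$ and $\ell=\sum_\tau\ell(w_\tau)$.
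\begin{enumerate}
\item Each $\mu_\tau$ is dominant for $L_I$.
\item Let $\lambda$ be obtained by averaging the $\mu_\tau$ over $\tau$ and over each general linear block, with zeros on the symplectic block. Then $\lambda$ is dominant, and $\phi$ is the eigensystem of the normalized induction of $\pi\otimes|\cdot|^{-\lambda}$.
\item Let $V_j$ be the algebraic representation of $L_j(F_\infty)$ whose highest weight is the part of $(\mu_\tau-\rho)_\tau$ in the block $L_j$. There are $q_j$ with
\[H^{q_j}(\mathfrak m_j,K_j;\pi_{j,\infty}\otimes V_j)\ne0\qquad\text{and}\qquad q=\ell+|I|+\sum_jq_j.\]
\end{enumerate}
\end{theorem}

This is the Poincar\'e dual form of \cite[Theorems 14, 18 and 19]{Fr98}. Indeed, by Theorem 18 there, $H_c^q(X_G)$ is dual to the $q$th relative Lie algebra homology of a space of automorphic forms. By Theorem 14, that space has a finite filtration whose graded pieces are summands of sums of modules induced from $\pi^\vee\otimes|\cdot|^\lambda\otimes\C[\mathfrak a]$. Here $\operatorname{Re}\lambda$ is dominant and $\mathfrak a$ is the split centre of $L_I$ modulo that of $G$. The homology of such a module is given by Shapiro's lemma and Kostant's theorem \cite[III.3.3]{BW}. The polynomial ring $\C[\mathfrak a]$ contributes only in degree $\dim\mathfrak a=|I|$.

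For the rest of the section, fix such data for an exceptional letter $\phi$, and put $i=q-\rk G$. Call $L_j$ a \emph{character block} if $\pi_j$ is one-dimensional. For any other block $\GL_N$, the classification of M\oe glin--Waldspurger \cite{MW} gives $N=ad$ with $a\ge2$, where $\pi_j$ is the residual representation formed from $d$ copies of a cuspidal representation of $\GL_a$. We call $(a,d)$ the \emph{type} of the block.

\begin{lemma}\label{local}
Let $L_j$ be a block that is not a character block. Then $q_j\ge r\rk L_j$. Moreover:
\begin{enumerate}
\item If $F$ is imaginary quadratic, then $q_j\ge\binom a2d^2$ for type $(a,d)$, and $q_j\ge2h-1$ for $L_j=\Sp_{2h}$.
\item If $F=\Q$, then $q_j\ge\lfloor a^2/4\rfloor d^2-\lfloor a/2\rfloor\binom d2$ for type $(a,d)$, and $q_j\ge2h-2$ for $L_j=\Sp_{2h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By strong approximation, no archimedean component of $\pi_j$ is one-dimensional. The first claim is then the vanishing of cohomology below the real rank \cite[V.3]{BW}, applied at each place.

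By Vogan--Zuckerman \cite{VZ}, each archimedean component is a module $A_{\mathfrak q}$ attached to a proper $\theta$-stable parabolic. Its cohomology begins in degree equal to half the codimension of the symmetric space of the Levi subgroup of $\mathfrak q$. For type $(a,d)$, the cuspidal representation is tempered at infinity by Clozel's purity lemma \cite[Lemme 4.9]{Clo}. So this Levi subgroup is $\GL_d(\C)^a$ at a complex place. At a real place it is $\GL_d(\C)^{\lfloor a/2\rfloor}$, times $\GL_d(\R)$ if $a$ is odd. This gives the formulas for type $(a,d)$. For $\Sp_{2h}(\C)$, the degree is the complex dimension of a nontrivial flag variety, which is at least $2h-1$.

For $\Sp_{2h}(\R)$, the Levi subgroup is a product of $\Sp_{2(h-k)}(\R)$ with unitary groups of total rank $k\geq1$. The degree is at least $kh-\binom k2-\lfloor k^2/4\rfloor$. This is at least $2h-2$ unless $k=1$ and $h\ge3$. In that case $A_{\mathfrak q}$ is holomorphic or antiholomorphic, and $\pi_j$ gives a nonzero Siegel modular form of level one, genus $h$ and weight $(m,1,\dots,1)$ for some $m$. A form whose last weight is less than $h/2$ is singular \cite{Wei}, so it is not killed by the Siegel operator. However, $\operatorname{diag}(1,\dots,1,-1)\in\GL_h(\Z)$ fixes the Fourier coefficients seen by the Siegel operator, and acts on them by $-1$ because the last weight is odd. So this case does not occur.
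\end{proof}

\subsection{Counting inversions}
An \emph{inversion} at $\tau$ is a positive root $\alpha$ with $\langle\mu_\tau,\alpha^\vee\rangle<0$. There are $\ell(w_\tau)$ of them, and
\begin{equation}\label{kostant}
\rho-\mu_\tau=\sum_{\alpha\text{ an inversion at }\tau}\alpha .
\end{equation}
Positive roots have the form $\epsilon_x\pm\epsilon_y$ or $2\epsilon_x$, and we say that these \emph{involve} the positions $x,y$ or $x$. An inversion \emph{crosses} $k\in S$ if it occurs in the unipotent radical of $P_{\{k\}}$. For an archimedean place $u$, the inversions at $u$ are those at the one or two embeddings inducing $u$. Let $\ell_u$ be their number.

\begin{lemma}\label{count}
Fix an archimedean place $u$.
\begin{enumerate}
\item Every $k\in I$ is crossed by an inversion at $u$.
\item All positions of a given character block are involved in the same number $\kappa$ of inversions at $u$, and $\kappa\ge1$.
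\item $\ell_u\ge|I|+\sum\rk L_j$, where the sum is over the character blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
The centre of $\mathfrak m_j$ acts trivially on $\pi_{j,\infty}\otimes V_j$, and $\pi_j$ is unitary. Hence $\lambda$ can be computed by averaging over the embeddings inducing $u$ alone. If no inversion at $u$ crosses $k$, then \eqref{kostant} gives $\lambda_1+\dots+\lambda_k=\rho_1+\dots+\rho_k$. By Theorem~\ref{franke}(2), some Weyl conjugate of $\rho-e$ has this same $k$th partial sum at every finite place. The dominant conjugate has the largest partial sums, so $e_1+\dots+e_k\le0$. This is impossible for a letter, which proves (1).

For a character block, $V_j$ is one-dimensional. So the entries of each $\mu_\tau$ in the block are consecutive, and they are $h,\dots,1$ for a block $\Sp_{2h}$. All positions of the block therefore compare in the same way with the other entries, and $\kappa$ is well defined. Since $\phi$ is exceptional, a character block is not all of $G$, so one of its ends lies in $I$. If $\kappa=0$, no inversion crosses either end, contradicting (1). This proves (2).

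For (3), delete a position from a character block of positive semisimple rank and renumber the entries. This removes exactly the inversions involving that position. Property (1) persists. In a general linear block, another position of the block has the same inversions. In the symplectic block, any deleted inversion $\epsilon_x\pm\epsilon_y$ is accompanied by the inversion $2\epsilon_x$, which crosses the same elements of $I$. So (2) persists too, and we can make $\sum\rk L_j$ deletions, each removing at least one inversion. Afterwards, (1) says that the simple reflection for each $k\in I$ occurs in a reduced word for one of the remaining Weyl elements. So at least $|I|$ inversions remain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{excbounds} for $r\ge2$]
Sum Lemma~\ref{count}(3) over the $r$ places and apply Lemma~\ref{local}. This gives $q\ge r(|I|+\rk L_I)=r\rk G$, that is, $i\ge(r-1)\rk G$.
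\end{proof}

When $r=1$, we gain from the fact that $-1$ is a unit.

\begin{proof}[Proof of Theorem~\ref{excbounds} for $F$ imaginary quadratic]
We claim that $\kappa\ge2$ for every character block of positive semisimple rank. For the symplectic block, inversions come in pairs $\epsilon_x\pm\epsilon_y$. In a general linear block, if $2\epsilon_x$ is an inversion then so is $\epsilon_x+\epsilon_y$ for $y$ in the block. Otherwise $\kappa=1$ and \eqref{kostant} would force $V_j$ to be $\det^{\pm1}$ or its conjugate. Then $\pi_j=\psi\circ\det$ with $\psi_\infty(-1)=-1$, which is impossible for an unramified Hecke character $\psi$.

Now delete all positions of the symplectic block if it is a character block, and shrink each character block $\GL_m$ to size $\min(m,2)$. Throughout, $\kappa\ge2$ for the blocks still to be shrunk. This is because a shrunken block keeps two positions, and only negative entries form inversions with a symplectic character block. So each deletion removes at least two inversions. Apply Lemma~\ref{count}(3) to what remains, and use $i=\ell+\sum_j(q_j-\rk L_j)$. We obtain
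\begin{equation}\label{imag}
i\ge|I|+\sum_{\text{character }\GL_m}\max(m-2,0)+\sum_{\text{character }\Sp_{2h}}h+\sum_{\text{other blocks}}(q_j-\rk L_j).
\end{equation}
We have $1+\max(m-2,0)\ge m/2$, and $1+\binom a2d^2-(ad-1)\ge ad/2$ for $a\ge2$. By Lemma~\ref{local}(1), a block $\Sp_{2h}$ contributes at least $h-1\ge(h-1)/2$. The number of general linear blocks is $|I|+1$ for $\GL_n$ and $|I|$ for $\Sp_{2n}$. Hence $i+1\ge n/2$ for $\GL_n$ and $i\ge(n-1)/2$ for $\Sp_{2n}$.

If $i=0$, then \eqref{imag} and Lemma~\ref{local} force $I=\emptyset$, with $G$ either $\GL_2$ or $\Sp_2$ and $\pi$ cuspidal. Conversely, cusp forms are a direct summand of the automorphic forms, and their eigensystems are letters by \cite{HM} and Lemma~\ref{decay}. So the degree-$0$ parts have dimensions $b$ and $b^\omega$.
\end{proof}

For $F=\Q$ we need the following consequence of \cite[Theorem F]{CL}.

\begin{theorem}[Chenevier--Lannes]\label{CL}
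An algebraic cuspidal representation of $\mathrm{PGL}_a$ over $\Q$ of level one has motivic weight at least $11$ if $a=2$, and at least $19$ if $a\ge3$. Here the motivic weight is the difference between the largest and smallest entries of the infinitesimal character.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{excbounds} for $F=\Q$]
Write $\mu$ for $\mu_\tau$. Since $\lambda$ is dominant, the character blocks are intervals arranged in decreasing order, and their entries are positive if $G$ is symplectic. So an inversion involves at most one position lying in a character block. Let $\ell'$ count the inversions that involve one, and put $\ell''=\ell-\ell'$.

Consider a character block with $m$ positions. If $\kappa=1$, it is a general linear block with $\pi_j$ trivial and $V_j=\det^{\pm1}$. Its cohomology then consists of multiples of the Euler class, so $q_j\ge m$. In all cases, therefore,
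\[\kappa m+q_j\ge\max(\kappa,2)\,m\ge\tfrac53m+\tfrac16\kappa m.\]
The numbers $\kappa m$ add up to $\ell'$. For each other block, let $\delta_j=\sum_x|\mu_x-\rho_x|$, summed over its positions. By \eqref{kostant}, $\sum_j\delta_j\le\ell'+2\ell''$. Also, $n+i$ is the sum of $\ell$, the $q_j$, and the number of general linear blocks. Combining these facts,
\begin{equation}\label{rational}
i-\tfrac23n\ \ge\ \#\{\text{general linear character blocks}\}+\sum_{\text{other blocks}}f_j .
\end{equation}
Here $f_j=q_j+1-\frac53ad+\frac16\delta_j$ for type $(a,d)$, and $f_j=q_j-\frac53h$ for $\Sp_{2h}$. In the latter case $q_j\ge\max(h,2h-2)$, so $f_j\ge-\frac43$.

In a block of type $(a,d)$, the entries of $\mu$ form $a$ strings of $d$ consecutive numbers. The first and last strings differ by the motivic weight $\mathsf w$ of the cuspidal representation, while the corresponding entries of $\rho$ differ by $(a-1)d$. Thus $\delta_j\ge d(\mathsf w-(a-1)d)$. Now apply Lemma~\ref{local}(2) and Theorem~\ref{CL}. For $a=2$ we get $f_j\ge\frac13(d^2-3d+3)$. For $a\ge3$ we get $f_j\ge1+d(\gamma(d-1)+\gamma')$, where
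\[\gamma=\lfloor a^2/4\rfloor-\tfrac12\lfloor a/2\rfloor-\tfrac{a-1}6\ge1,\qquad\gamma'=\lfloor a^2/4\rfloor-\tfrac{11a-20}6\ge-\tfrac16.\]
So $f_j\ge\frac13$ for the types $(2,1)$ and $(2,2)$, and $f_j\ge\frac56$ for all other types.

For $\Sp_{2n}$, inequality \eqref{rational} gives $i\ge\frac23n-\frac43$. For $\GL_n$, its right side is at least $\frac23$ unless there is a single block, of type $(2,1)$ or $(2,2)$. In that case $\mu=\rho$ and $\delta_j=0$, contradicting $\delta_j\geq d(11-d)$. Finally, $E^\omega$ vanishes in degree $0$ because $H^{n^2}(\Sp_{2n}(\Z);\Q)=0$ for $n\ge1$ \cite{BSRS}.
\end{proof}

\section{Consequences for the Betti numbers}\label{conseq}

In this section, we deduce the corollaries stated in the introduction.

\subsection{Growth}
For a bigraded space $V$, put $\ch V=\sum\dim V_{n,i}\,t^nz^i$. Let
\[f=\ch U_1,\qquad g=\ch E+\sum_\chi\Big(1-\frac1{\ch U_\chi}\Big),\]
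where the sum is over the $\chi$ that do not factor through the class group. For a free product of connected graded algebras, $1/\ch-1$ is additive. Theorem~\ref{main} and Proposition~\ref{charbounds}(1) therefore give $1/\ch U=1+c(1/f-1)-g$, and
\begin{equation}\label{series}
\sum_{n,i}\beta_{n,i}t^nz^i=\ch U\cdot\Big(\frac{\ch M_1}f+\ch E^\omega\Big)=\frac{\ch M_1+f\ch E^\omega}{c-(c-1)f-fg}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cortop}]
The space $X_{\GL_1}$ is a disjoint union of $c$ tori of dimension $r-1$. So $U_1$ in rank one is the cohomology of one such torus. At $z=0$, Proposition~\ref{charbounds} and Theorem~\ref{excbounds} now give $f=1+t$, $\ch M_1=1$, $g=bt^2$ and $\ch E^\omega=b^\omega t$. Substitute these into \eqref{series}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corgrowth}]
For each word $\phi$ in $M$, at least $c-1$ characters $\chi$ of the class group make the junction in $\lt\chi\phi$ unlinked. For each of them, Proposition~\ref{unlinked} shows that multiplication by the degree-$0$ generator of $U_{\lt\chi}$ embeds $M_\phi$ in $M_{\lt\chi\phi}$. The resulting words are all distinct, which proves (1).

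By Proposition~\ref{charbounds} and Theorem~\ref{excbounds}, the numerator and denominator in \eqref{series} lie in $\Z[t][[z]]$. Write the denominator as $D(t)-d_1(t)z-d_2(t)z^2-\cdots$. Expanding in $z$ proves (2).

If $r\ge2$, then $D=1-(c-1)t$ and the numerator is $1$ at $z=0$. The coefficient of $z^i$ is $d_1^i/D^{i+1}$ plus terms with poles of lower order. The polynomial $d_1$ has nonnegative coefficients, and its linear coefficient is $(c-1)(r-1)>0$. So the pole at $t=1/(c-1)$ has order exactly $i+1$, which proves (3).
\end{proof}

\subsection{Vanishing}

\begin{proof}[Proof of Corollary~\ref{corvanish}]
Fix $0<\theta\le1$, and call $i-\theta n$ the \emph{excess} of the bidegree $(n,i)$. By Proposition~\ref{charbounds}, $U_1$ has excess at least $-\theta$ and $M_1$ has excess at least $0$. Since $c=1$, the positive-rank part of each other $U_\chi$ has excess at least $\theta$.

Write $M_\phi$ as a tensor product as in Section~\ref{free}. Every factor from $U_1$ is followed by a factor from $E$, from $E^\omega$, or from some $U_\chi$ with $\chi\ne1$. Suppose that $E$ has excess at least $\theta$ and that $E^\omega$ has excess at least $\theta-\gamma$, where $\gamma\ge0$. Then $M$ has excess at least $-\gamma$. By Theorem~\ref{excbounds}, we may take
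\[(\theta,\gamma)=\big(\min(1,\tfrac{r-1}3),\,0\big),\qquad(\tfrac23,\,2),\qquad(\tfrac15,\,\tfrac25)\]
in the three cases. In the last case, $b=0$ ensures that $i\ge1$ on $E$, so that $n+1\le2i+3\le5i$.
\end{proof}

\begin{proof}[Proof of the claim in Example~\ref{ex29}]
Take a newform of weight $2$ and level $29$ with quadratic character. Its base change to $F=\Q(\sqrt{29})$ is a Hilbert cusp form of level one and weight $(2,2)$. This contributes to $H_c^2(X_{\GL_2})$, and so gives a nonzero element $y\in E_{2,1}$. Let $x$ generate $U_{1,0}$. By Theorem~\ref{main}, $(xy)^m\cdot1$ is a nonzero element of $M_{3m,m}$.
\end{proof}

\end{document}
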